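\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\begin{center} Semisimple orbits of $p$-adic Lie algebras and the
factorization of random polynomials \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

2020 AMS Subject Classifications: 11S05, 11S15, 20G25, 05A15

Proposed running head: Semisimple orbits over local fields

\begin{abstract}
A random semisimple orbit of $gl(n,q)$ has the cycle type of a riffle
shuffle. We find the corresponding law over the integers of a local field,
where the splitting type takes the place of the cycle type. It is given by
rational functions of the size $q$ of the residue field. These functions are
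the same for all local fields, wild ramification included, and they satisfy a
reciprocity law under $q \mapsto 1/q$. This proves in full a conjecture of
Bhargava, Cremona, Fisher and Gajovi\'c. Both statements are proved for the
joint law of the splitting type and the index in the maximal order. They are
also proved for the symplectic and orthogonal Lie algebras in every odd residue
characteristic.
\end{abstract}

\section{Introduction}

Diaconis, McGrath and Pitman \cite{DMP} showed that the degrees of the factors
of a random monic polynomial over $\mathbb{F}_q$ are distributed like the cycle
lengths of a riffle shuffle with $q$ piles. Fulman \cite{F} put this in Lie
theoretic form. A polynomial is a semisimple adjoint orbit, and its
factorization is a conjugacy class $\Phi$ of the Weyl group. For types $A$ and
$B$ in very good characteristic he proved that $\Phi$ has the law given by a
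shuffle $H_{W,q}$. In particular this law is a rational function of $q$ which
does not see the characteristic. He noted that $\Phi$ is the Frobenius class at
an unramified prime, and suggested that finer data could be useful in number
theory.

The refinement proposed in \cite{F} was to elements of $W$. Here we refine
$\Phi$ in another direction, by lifting the orbit from $\mathbb{F}_p$ to
$\mathbb{Z}_p$. The cycle type then becomes the splitting type, which lists the
ramification indices and residue degrees of the factors and makes sense at
ramified primes too. Fix a splitting type. Let $\rho(p)$, $\alpha(p)$ and
$\beta(p)$ be its probability among all polynomials of degree $n$ over
$\mathbb{Z}_p$, among the monic ones, and among the monic ones congruent to
$x^n$. Bhargava, Cremona, Fisher and Gajovi\'c \cite{BCFG} conjectured that
these are rational functions of $p$, valid for every prime, and that
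\[ \rho(p)=\rho(1/p), \qquad \alpha(p)=\beta(1/p). \]
They proved this for $n \leq 3$, and they proved its analog for the number of
roots. Totally split polynomials had been treated in \cite{BGMR}. For tame
splitting types, rationality is the subject of \cite{DD} and \cite{Y}, and G,
Wei and Yin \cite{GWY} proved the statement about $\rho$ in the tame case. (We
recall that one version of \cite{GWY} announced the wild case, through a
resolution of the resultant locus. The version we have seen claims only the
tame case. None of these results is used below.)

Section \ref{definition} defines series $A$, $B$ and $P$, whose coefficients
are rational functions of two variables $q$ and $u$, by an explicit recursion.
Theorem \ref{reciprocity} is their reciprocity law. Section \ref{semisimple}
contains the main result, Theorem \ref{main}: over every local field, these
series give the joint law of the splitting type and of the index of a random
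polynomial. At $u=1$ this is the conjecture of \cite{BCFG}. At $u^2=q$ the same
functions give the masses of Serre \cite{S} and Bhargava \cite{Bh}. Section
\ref{classical} proves uniformity and reciprocity in types $B$, $C$ and $D$ for
all odd $p$. To our knowledge the results on the index and on these types are
new in any form at wild primes.

The method avoids listing the extensions of the ground field, whose number and
discriminants vary irregularly at wild primes. Instead we show that the roots
lying in a cluster behave, in law, like the roots of a fresh random polynomial
over another local field. The algebra behind this is the theory of Newton
polygons and key polynomials of Ore \cite{O}, MacLane \cite{M}, and Gu\`ardia,
Montes and Nart \cite{GMN}. Our clusters are open versions of the diskoids of
\cite{Ru}, and Lemma \ref{index} is a form of the theorem of the index in
\cite{GMN}. We prove what is needed from this theory. Products ordered by slope
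are borrowed from Harder--Narasimhan recursions, as in \cite{Re}.

\section{Definition and Properties of the Series $A$ and $B$} \label{definition}

Let $t_{e,f}$, for $e,f \geq 1$, be variables, with $t_{e,f}$ of degree $ef$. A
{\it splitting type} of degree $n$ is a monomial of degree $n$ in these
variables. We work in the ring of series $F=\sum_{n \geq 0}F_n$, where $F_n$ is
a linear combination of splitting types of degree $n$ with coefficients in
$\mathbb{Q}(q^{1/2},u)$. For now $q$ and $u$ are indeterminates. Fix
$s \in \{1,q^{1/2},-q^{1/2}\}$. Until Section \ref{classical} only $s=1$ is
needed.

Define ring homomorphisms, each fixing the symbols not mentioned, by
\begin{gather*}
\Psi_k:(q^{1/2},u,t_{e,f}) \mapsto (q^{k/2},u^k,t_{e,kf}), \qquad
R_k: t_{e,f} \mapsto t_{ke,f},\\
\iota:(q^{1/2},u) \mapsto (q^{-1/2},u^{-1}).
\end{gather*}
Put $\kappa_n=q^{-n(n+1)/2}u^{n(n-1)}$. Let $Z$, $Y$ and $\nabla$ be the linear
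operators which multiply $F_n$ by $q^{-n}$, $(u^2/q)^n$ and $\kappa_ns^n$
respectively. Conjugation by $\iota$ inverts all three. Put
$F^*=Z^{-1}\iota F$. Then $*$ is a ring involution commuting with every
$\Psi_k$.

For $\xi$ with constant term $0$, let
$\Exp(\xi)=\exp(\sum_{k \geq 1}\Psi_k\xi/k)$. This is a bijection onto the
series with constant term $1$. It turns sums into products and commutes with
$*$. When $q$ is specialized to a prime power (always after the $\Psi_k$ have
been applied),
\begin{equation} \label{euler}
\prod_{\psi}\Psi_{\deg\psi}\Exp(\xi)=\Exp((q-1)\xi),
\end{equation}
where $\psi$ runs over the monic irreducible polynomials over $\mathbb{F}_q$
with $\psi(0) \neq 0$. This follows by taking logarithms, since
$\sum_{\deg\psi \mid m}\deg\psi=q^m-1$.

A rational number $\lambda$ is always written in lowest terms as $h/e$ with
$e \geq 1$. For a series $C$ with constant term $1$, define the operator
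\[ [C]_\lambda=\sum_{l \geq 0}\omega(\lambda,l)\,R_e(C_l)\,Y^{hl}, \qquad
\omega(\lambda,l)=q^{-(nk+k+n+l)/2}\,u^{(n-1)k}s^k, \]
where $n=el$, $k=hl$, and $R_e(C_l)$ acts by multiplication. The exponent of
$q$ is an integer because $e$ and $h$ are not both even. Note that $[C]_0$ is
multiplication by $ZC$. Products of these operators are written with $\lambda$
increasing from left to right.

\begin{lemma} \label{operators} Let $\tau=Z\iota$. Then
\[ [C]_\lambda[C']_\lambda=[CC']_\lambda, \qquad
\nabla[C]_\lambda\nabla^{-1}=[C]_{\lambda+1}, \qquad
\tau[C]_\lambda\tau^{-1}=[C^*]_{-\lambda}. \]
\end{lemma}

\begin{proof}
Moving $Y^{hl}$ past $R_e(C'_{l'})$ produces the factor $(u^2/q)^{ehll'}$. Also
$\omega(\lambda,l)$ is $(u^2/q)^{ehl^2/2}$ times the $l$th power of a quantity
independent of $l$. This gives the first identity.

Conjugation by $\nabla$ turns multiplication by an element $G$ of degree $n$
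into $\kappa_ns^nGY^n$. Replacing $k$ by $k+n$ has the same effect on the $l$th
term of $[C]_\lambda$, which gives the second identity.

Finally $\iota C_l=q^{-l}C^*_l$, and conjugation by $Z$ multiplies the $l$th
term by $q^{-n}$. The third identity now follows from
$q^{-l-n}\,\iota\,\omega(\lambda,l)=\omega(-\lambda,l)$.
\end{proof}

A {\it family} of period $N \in \{1,2\}$ is a collection of series
$C^\lambda$, $\lambda \in \mathbb{Q}$, with constant term $1$ and with
$C^\lambda=C^{-\lambda}=C^{\lambda+N}$. Its {\it dual} is the family
$1/(C^\lambda)^*$. To a family we attach the equation
\begin{equation} \label{eq}
V=\Big(\prod_{0<\lambda \leq N}[C^\lambda]_\lambda\Big)\nabla^NV, \qquad V_0=1.
\end{equation}
Only finitely many factors contribute in each degree. There is a unique
solution, because $(\kappa_ns^n)^N \neq 1$ for $n \geq 1$.

\begin{lemma} \label{dual} If $V$ solves (\ref{eq}) for a family, then
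$\tau[C^0]_0V$ solves (\ref{eq}) for the dual family. \end{lemma}

\begin{proof}
Put $U=[C^0]_0V$. Since $[C^N]_N\nabla^N=\nabla^N[C^0]_0$, we have
$U=(\prod_{0 \leq \lambda<N}[C^\lambda]_\lambda)\nabla^NU$. Apply $\tau$, and
then invert the operator on the right. By Lemma \ref{operators},
\[ \tau U=\nabla^N\Big(\prod_{-N<\lambda \leq 0}
[1/(C^\lambda)^*]_\lambda\Big)\tau U
=\Big(\prod_{0<\lambda \leq N}[1/(C^\lambda)^*]_\lambda\Big)\nabla^N\tau U. \]
\end{proof}

{\bf Definition:} Take $s=1$. Let $b$ be the series with $b_0=0$ and
$b_1=t_{1,1}$ such that $V=Z\Exp(b)$ solves (\ref{eq}) for the constant family
$C^\lambda=\Exp((q-1)b)$ of period $1$. Put
\[ B=\Exp(b), \qquad A=Z\Exp(qb), \qquad
P_n=\frac{\Exp((q+1)b)_n}{1+q+\cdots+q^n}. \]

To see that $b$ exists and is unique, look at (\ref{eq}) in degree $n$. The
unknown $b_n$ enters the left side with coefficient $q^{-n}$. It enters the
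right side through $\nabla V$, with coefficient $q^{-n}\kappa_n$, and through
the slope $\lambda=1$, with coefficient $q^{-n}\kappa_n(q-1)$. So the equation
expresses $(1-q\kappa_n)b_n$ in terms of $b_1,\ldots,b_{n-1}$. For $n=1$ it
reads $0=0$, and for $n \geq 2$ it determines $b_n$.

Some examples and comments may help.

\begin{itemize}
\item In degree two,
\begin{align*}
A_2&=\frac{q-1}{q^2-u^2}\Big(u\,t_{2,1}+\frac{q}{2}(t_{1,1}^2+t_{1,2})\Big),\\
B_2&=\frac{q-1}{q^2-u^2}\Big(qu\,t_{2,1}+\frac{u^2}{2}(t_{1,1}^2+t_{1,2})\Big).
\end{align*}

\item The coefficient of $t_{3,1}$ in $A_3$ is
$(q-1)(q^2u^2+u^4)/(q^5-u^6)$. At $u=1$ its coefficient in $P_3$ is
$q^2/(1+q+q^2+q^3+q^4)$.

\item If $B$ is replaced by $1/(1-t_{1,1})$, then $Z\Exp(qb)$ becomes the
generating function for the factorization of polynomials over $\mathbb{F}_q$.
By \cite{DMP} this is the cycle index of the shuffles $H_{S_n,q}$. Thus $B$ is
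the correction which ramification makes to the shuffle.

\item The coefficients of $A$ and $B$ lie in $\mathbb{Q}(q,u)$. Their
denominators are products of powers of $q$ and of factors $1-(q\kappa_m)^j$
with $m \geq 2$.

\item Apart from $\iota$, everything above makes sense when the coefficients
are functions of a prime power $q$ and a real number $0<u \leq 1$. The
uniqueness statements remain true there, since $q\kappa_n<1$ for $n \geq 2$ and
$|\kappa_ns^n|<1$ for $n \geq 1$.
\end{itemize}

\begin{theorem} \label{reciprocity} We have $b^*=qb$. Consequently
$\iota A=B$ and $\iota P_n=P_n$. \end{theorem}

\begin{proof}
Put $C=\Exp((q-1)b)$ and $b'=q^{-1}b^*$, so that $b'_1=t_{1,1}$. We have
$A=[C]_0ZB$, and
\[ \iota A=\Exp(qb)^*=\Exp(b'), \qquad
1/C^*=\Exp((1-q^{-1})b^*)=\Exp((q-1)b'). \]
By Lemma \ref{dual}, $\tau A=Z\Exp(b')$ solves (\ref{eq}) for the constant
family $\Exp((q-1)b')$. So $b'=b$ by uniqueness, and $\iota A=B$. It follows
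that $(q+1)b$ is fixed by $*$. Hence $\iota$ multiplies both the numerator and
the denominator of $P_n$ by $q^{-n}$.
\end{proof}

\section{Semisimple Orbits over Local Fields} \label{semisimple}

Let $K$ be a non-archimedean local field of any characteristic. Let $O$ be its
ring of integers, $\pi$ a uniformizer, and $\mathbb{F}_q$ the residue field, of
characteristic $p$. Let $v$ be the valuation on $\bar K$ with $v(\pi)=1$. The
semisimple orbits of $gl(n)$ with invariants in $O$ correspond to the monic
polynomials $g \in O[x]$ of degree $n$. A random orbit is obtained by choosing
the coefficients from Haar measure.

Almost every $g$ is squarefree. Let $(e_i,f_i)$ be the ramification indices and
residue degrees of its irreducible factors. Let $q^{\ind(g)}$ be the index of
$O[x]/(g)$ in the maximal order of $K[x]/(g)$. Define
\[ t(g)=\prod_it_{e_i,f_i}, \qquad \Delta(g)=2\ind(g)+\sum_if_i(e_i-1). \]
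For example, if the discriminant of $g$ is a unit then $\Delta(g)=0$, and $t(g)$
records the class $\Phi$ of the reduction of $g$. If no $e_i$ is divisible by
$p$, then $\Delta(g)$ is the valuation of the discriminant.

For $0<u \leq 1$, let $\alpha_n$ be the expectation of $u^{\Delta(g)}t(g)$. Let
$\beta_n$ be the same expectation conditional on $g \equiv x^n \pmod \pi$. Now
let $F \in O[x]$ have $n+1$ Haar distributed coefficients. Let $g$ be the monic
polynomial formed from the integral roots of $F$, and $g'$ the one formed from
the inverses of the other roots. Then $t(g)t(g')$ is the splitting type of $F$.
Let $\rho_n$ be the expectation of $u^{\Delta(g)+\Delta(g')}t(g)t(g')$.

\vspace{1ex}

{\bf Conjecture} (\cite{BCFG}, Conjecture 1.2){\bf :} For $K=\mathbb{Q}_p$ and
$u=1$, the coefficients of $\alpha_n$, $\beta_n$ and $\rho_n$ are rational
functions of $p$. The substitution $p \mapsto 1/p$ exchanges $\alpha_n$ with
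$\beta_n$ and fixes $\rho_n$.

\vspace{1ex}

Theorem \ref{main} below proves this. Four lemmas come first. Roots are always
counted with multiplicity.

Let $L$ be a local field with normalized valuation $w$, uniformizer $\varpi$
and residue field $\mathbb{F}_Q$. For nonzero $y,y' \in \bar L$, write
$y \sim y'$ if $w(y-y')>w(y)$. A {\it label} is a pair $\Omega=(\lambda,\psi)$,
where $\lambda=h/e$ is rational and $\psi$ is a monic irreducible polynomial
over $\mathbb{F}_Q$ with $\psi(0) \neq 0$. Write $f=\deg\psi$. An element $y$
has label $\Omega$ if $w(y)=\lambda$ and the residue of $y^e/\varpi^h$ is a root
of $\psi$. Every nonzero $y$ has exactly one label, which depends only on the
class of $y$ under $\sim$.

\begin{lemma} \label{newton} A monic $G \in L[y]$ with $G(0) \neq 0$ has
$efd_\Omega$ roots with label $\Omega$, for some integer $d_\Omega$. Given
non-negative integers $d_\Omega$, almost all zero, put
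$l_\lambda=\sum_\psi fd_{(\lambda,\psi)}$, $n_\lambda=el_\lambda$ and
$k_\lambda=hl_\lambda$. The set of $G$ with these multiplicities has volume
\begin{equation} \label{volume}
\prod_\lambda Q^{-(n_\lambda k_\lambda+k_\lambda+n_\lambda+l_\lambda)/2}
\prod_{\lambda<\lambda'}Q^{-k_\lambda n_{\lambda'}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\deg G$, and let $\nu_j$ be the sum of the $j$ smallest valuations of
roots. The coefficient of $y^{n-j}$ has valuation at least $\nu_j$. Consider the
side of the Newton polygon belonging to $\lambda$, and the indices $j$ on it
with $\nu_j \in \mathbb{Z}$. Divide the corresponding coefficients by
$\varpi^{\nu_j}$ and reduce. Up to a nonzero scalar, the results are the
coefficients of the residual polynomial $\prod_\psi\psi^{d_{(\lambda,\psi)}}$;
one sees this by substituting $\varpi^{h/e}y$ for $y$ and reducing. The scalar
is determined by the preceding side.

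Thus prescribing the $d_\Omega$ amounts to confining the coefficient of
$y^{n-j}$ to one coset of $\varpi^{\lfloor\nu_j\rfloor+1}O_L$, for each
$1 \leq j \leq n$. The formula follows from
$\sum_{j=1}^{n}(\lfloor jk/n\rfloor+1)=(nk+k+n+\gcd(n,k))/2$, applied to each
side.
\end{proof}

Now let $\phi \in K[x]$ be monic and irreducible of degree $m$, with a root
$\theta$. Put $L=K(\theta)$, and let $\gamma$ be an integer. We call
\[ X=\{x \in \bar K: w(\phi(x))>\gamma\}, \]
with the data $\phi$ and $\gamma$, a {\it cluster} if it contains no element of
degree less than $m$ over $K$. Let $e_X$ and $f_X$ be the ramification index and
residue degree of $L/K$. Thus $m=e_Xf_X$, $w=e_Xv$ and $Q=q^{f_X}$. The simplest
clusters have $\phi=x$.

If $\theta'$ is a root of $\phi$ nearest to $x$, then
$w(\phi(x))=\sum_i\min(w(x-\theta'),w(\theta'-\theta_i))$, summed over the roots
of $\phi$. This is a continuous, strictly increasing function of
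$w(x-\theta')$, and by conjugacy it is the same function for each $\theta'$. So
$X$ is a union of open discs, permuted transitively by ${\rm Aut}(\bar K/K)$.
Let $D$ be the disc containing $\theta$, and let $c$ be the number of roots of
$\phi$ in $D$. There are $m/c$ discs. Wild ramification allows $c>1$.

A polynomial with no zero in a disc is constant on it up to $\sim$, because each
of its linear factors is. Hence
\begin{equation} \label{constant}
a(x) \sim a(\theta) \qquad \mbox{for $x \in D$ and nonzero $a \in K[x]$ with
$\deg a<m$.}
\end{equation}
So for $x \in D$, every element of $L^\times$ is equivalent under $\sim$ to an
element of $K(x)$. In particular, the ramification index and residue degree of
$K(x)$ are multiples of $e_X$ and $f_X$.

Every $g \in K[x]$ can be written uniquely as $\sum_ja_j\phi^j$ with
$\deg a_j<m$. Put $Tg=\sum_ja_j(\theta)y^j$. The map $T:K[x] \to L[y]$ is a
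$K$-linear bijection. It need not be multiplicative.

\begin{lemma} \label{transfer} Let $X$ be a cluster.
\begin{enumerate}
\item[(a)] Suppose $\phi \nmid g$, and let $y \neq 0$ have $w(y)>\gamma$. The
number of roots $x \in D$ of $g$ with $\phi(x) \sim y$ is $c$ times the number
of roots $y' \sim y$ of $Tg$.
\item[(b)] A monic polynomial over $K$ with all its roots in $X$ has degree $md$
for some $d$. Let $\M_d(X)$ be the set of those of degree $md$. Then $T$ maps
$\M_d(X)$ onto the set of monic polynomials of degree $d$ over $L$ whose roots
all satisfy $w>\gamma$.
\item[(c)] If $g \in \M_d(X)$ and $x \notin X$, then $w(g(x))=d\,w(\phi(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed disc $E$ of rational radius, let $w_E(F)=\min_{x \in E}w(F(x))$ be
the Gauss valuation. If $w_E(F-G)>w_E(G)$, then after rescaling $F$ and $G$ have
the same reduction. So they have equally many zeros in each maximal open subdisc
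of $E$. This is Rouch\'e's theorem.

Put $G(x)=(Tg)(\phi(x))$. Let $E \subset D$ be a closed disc containing a root
of $\phi$. The reduction of $\phi$ on $E$ is not constant, so
\[ w_E(G)=\min_j\big(w(a_j(\theta))+jw_E(\phi)\big). \]
By (\ref{constant}), $w_E(a_j-a_j(\theta))>w(a_j(\theta))$ whenever
$a_j \neq 0$. Hence $w_E(g-G)>w_E(G)$.

The points of $D$ other than the roots of $\phi$ are partitioned into the
maximal open discs containing no root of $\phi$. Each of these is a maximal open
subdisc of some $E$ as above, so $g$ and $G$ have equally many zeros in it. On
each of them $\phi$ is constant up to $\sim$. It therefore suffices to prove (a)
with the roots of $G$ in place of those of $g$.

Now $G$ is a scalar times $\prod(\phi-y')$, over the roots $y'$ of $Tg$. If
$w(y') \leq \gamma$, then $\phi-y'$ has no zero in $D$. If $w(y')>\gamma$, then
$w_E(\phi)<w(y')$ for all large enough closed discs $E \subset D$ about
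$\theta$. So $\phi-y'$ has $c$ zeros in $D$, by Rouch\'e's theorem. This proves
(a).

A polynomial over $K$ has equally many roots in each of the $m/c$ discs of $X$.
By (a) and the identity $T(\phi g)=y\,Tg$, the number of roots of $g$ in $X$ is
therefore $m$ times the number of roots of $Tg$ with $w>\gamma$. Since
$\deg Tg=\lfloor\deg g/m\rfloor$, (b) follows. In (c), $g$ has $d$ times as many
roots as $\phi$ in each disc, and all points of a disc are at the same distance
from $x$.
\end{proof}

By (b), $\M_d(X)$ is a translate of a lattice. We give it the Haar probability
measure.

If $x \in X$ is not a root of $\phi$, choose a conjugate $x' \in D$, and define
the label of $x$ to be that of $\phi(x')$. This is well defined. For if an
automorphism $\sigma$ carries one point of $D$ into $D$, then
$\sigma\theta \in D$. By (\ref{constant}), $\sigma a \sim a$ for all
$a \in L^\times$. So $\sigma$ fixes $\mathbb{F}_Q$ and the class of $\varpi$,
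and hence preserves labels. For $\lambda>\gamma$, let $X_\Omega$ be the set of
points of $X$ with label $\Omega=(\lambda,\psi)$.

\begin{lemma} \label{branch} Each $X_\Omega$ is a cluster, with ramification
index $ee_X$, residue degree $ff_X$, and $\gamma_\Omega=e^2f\lambda$. Every
$g \in \M_d(X)$ prime to $\phi$ factors uniquely as $\prod_\Omega g_\Omega$ with
$g_\Omega \in \M_{d_\Omega}(X_\Omega)$, where the $d_\Omega$ are the
multiplicities of $Tg$. If $g$ is Haar distributed, then given the $d_\Omega$,
the $g_\Omega$ are independent and Haar distributed. \end{lemma}

\begin{proof}
Lift $\psi$ to a monic $\hat\psi \in O_L[y]$, and define $\phi_\Omega$ by
$T\phi_\Omega=\varpi^{hf}\hat\psi(y^e/\varpi^h)$. It is monic of degree $mef$,
and by Lemma \ref{transfer} its roots lie in $X_\Omega$.

Let $x \in X_\Omega \cap D$. The field $K(x)$ contains $\phi(x)$, and it contains
$L^\times$ up to $\sim$. So its ramification index and residue degree are
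multiples of $ee_X$ and $ff_X$. Thus every element of $X_\Omega$ has degree at
least $mef$, and $\phi_\Omega$ is irreducible with the stated invariants.

For $x \in D$, the nonzero terms of the expansion of $\phi_\Omega(x)$ in powers
of $\phi(x)$ are equivalent under $\sim$ to the corresponding terms of
$(T\phi_\Omega)(\phi(x))$. So $w(\phi_\Omega(x))>ef\lambda$ if $x$ has label
$\Omega$. Otherwise the terms of least valuation do not cancel, and
\begin{equation} \label{value}
w(\phi_\Omega(x))=ef\min(\lambda,w(\phi(x))).
\end{equation}
For $x \notin X$, Lemma \ref{transfer}(c) gives
$w(\phi_\Omega(x)) \leq ef\gamma$. Hence
$X_\Omega=\{x:w(\phi_\Omega(x))>ef\lambda\}$. The normalized valuation of the
field defined by $\phi_\Omega$ is $ew$, so $\gamma_\Omega=e^2f\lambda$. This is
an integer.

The sets $X_\Omega$ are disjoint and stable under conjugation, which gives the
factorization. Lemma \ref{transfer}(a) gives the degrees. Put
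$n_\Omega=efd_\Omega$, so that $\deg g_\Omega=mn_\Omega$. By (\ref{value}) and
Lemma \ref{transfer}(c) for $X_\Omega$,
\begin{equation} \label{res}
v(\Res(g_\Omega,g_{\Omega'}))=f_X\,n_\Omega n_{\Omega'}\min(\lambda,\lambda')
\qquad (\Omega \neq \Omega').
\end{equation}
Multiplication is a bijection from $\prod_\Omega\M_{d_\Omega}(X_\Omega)$ onto
the set of $g$ with the given multiplicities. Its Jacobian is, up to sign, the
product of the pairwise resultants. By (\ref{res}) this has constant nonzero
absolute value, so the last assertion follows from the change of variables
formula.
\end{proof}

Call a cluster {\it integral} if $v \geq 0$ on it. Suppose that $X$ is integral
or that $\phi=x$. For squarefree $g \in \M_d(X) \cap O[x]$, define the relative
invariants
\[ t_X(g)=\prod_it_{e_i/e_X,\,f_i/f_X}, \qquad
\Delta_X(g)=\frac{\Delta(g)-d\,\Delta(\phi)}{f_X}-d(d-1)\gamma. \]

\begin{lemma} \label{index} If $d=1$, then $t_X(g)=t_{1,1}$ and
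$\Delta_X(g)=0$. In general, if $g$ is prime to $\phi$ and
$\lambda_1,\ldots,\lambda_d$ are the valuations $w$ of the roots of $Tg$, then
\[ \Delta_X(g)+d(d-1)\gamma=\sum_{i \neq j}\min(\lambda_i,\lambda_j)
+\sum_\Omega f\,\Delta_{X_\Omega}(g_\Omega). \]
\end{lemma}

\begin{proof}
For $0 \leq j<m$, choose $\eta_j \in K[x]$ monic of degree $j$ with
$v(\eta_j(\theta))$ maximal. These polynomials are orthogonal at $\theta$,
meaning that $v(\sum_jc_j\eta_j(\theta))=\min_jv(c_j\eta_j(\theta))$ for
$c_j \in K$.

For any orthogonal sequence of monic polynomials of degrees $0,\ldots,m-1$, the
elements $\pi^{-\lfloor v(\eta_j(\theta))\rfloor}\eta_j(\theta)$ form a basis of
$O_L$. Each of the valuations $0,1/e_X,\ldots,(e_X-1)/e_X$ occurs $f_X$ times in
this basis. Hence $\ind(\phi)=\sum_j\lfloor v(\eta_j(\theta))\rfloor$ and
\[ \Delta(\phi)=2\sum_jv(\eta_j(\theta)). \]
The same applies to any monic irreducible polynomial in $O[x]$.

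If $d=1$, then $g$ is irreducible with invariants $(e_X,f_X)$. By
(\ref{constant}), the $\eta_j$ are orthogonal at a root of $g$, with the same
valuations. This proves the first assertion.

Next let $\theta' \in D$ be a root of $\phi_\Omega$. The polynomials
$\eta_i\phi^j$, with $i<m$ and $j<ef$, are orthogonal at $\theta'$. Indeed, in a
sum $\sum_{j<ef}a_j(\theta')\phi(\theta')^j$ the terms of least valuation have
their $j$ in one class modulo $e$. If they cancelled, a root of $\psi$ would
satisfy a nonzero polynomial over $\mathbb{F}_Q$ of degree less than $f$.
Therefore
\[ \Delta(\phi_\Omega)=ef\,\Delta(\phi)+f_X\,ef(ef-1)\lambda. \]
Substituting this and $\gamma_\Omega=e^2f\lambda$ in the definition of
$\Delta_{X_\Omega}$ gives
\[ \Delta(g_\Omega)=n_\Omega\Delta(\phi)+f_X\big(n_\Omega(n_\Omega-1)\lambda
+f\,\Delta_{X_\Omega}(g_\Omega)\big). \]
For coprime monic $g_1,g_2 \in O[x]$, the ring $O[x]/(g_1g_2)$ has index
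$q^{v(\Res(g_1,g_2))}$ in $O[x]/(g_1) \times O[x]/(g_2)$. Thus
$\Delta(g_1g_2)=\Delta(g_1)+\Delta(g_2)+2v(\Res(g_1,g_2))$. Now sum over
$\Omega$ and use (\ref{res}).
\end{proof}

\begin{theorem} \label{main} For every non-archimedean local field $K$, every
$n$ and every $0<u \leq 1$,
\[ \alpha_n=A_n, \qquad \beta_n=B_n, \qquad \rho_n=P_n. \]
Thus these expectations are rational functions of $q$ and $u$ which do not
otherwise depend on $K$, and
\[ \alpha_n(q,u)=\beta_n(1/q,1/u), \qquad \rho_n(q,u)=\rho_n(1/q,1/u). \]
In particular the conjecture of \cite{BCFG} holds for all splitting types and
all primes. \end{theorem}

\begin{proof}
Let $X$ be an integral cluster, and let $g$ be Haar distributed in $\M_d(X)$.
The first step is to show that the law of $(t_X(g),\Delta_X(g))$ depends only on
$Q$ and $d$.

By Lemma \ref{transfer}(b), $\varpi^{-d\gamma}(Tg)(\varpi^\gamma y)$ is Haar
distributed among the monic polynomials congruent to $y^d$. This rescaling
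lowers every $\lambda$ by $\gamma$, and leaves $e$ and $\psi$ unchanged. In terms
of the lowered slopes, which are positive, the probability of given
multiplicities $d_\Omega$ is $Q^d$ times (\ref{volume}). Lemma \ref{index}
becomes
\begin{equation} \label{delta}
\Delta_X(g)=\sum_\lambda(n_\lambda-1)k_\lambda
+2\sum_{\lambda<\lambda'}k_\lambda n_{\lambda'}
+\sum_\Omega f\,\Delta_{X_\Omega}(g_\Omega).
\end{equation}
Also $t_X(g)$ is the product of the $t_{X_\Omega}(g_\Omega)$, after the two
subscripts of each variable are multiplied by $e$ and $f$. By Lemma
\ref{branch}, the $g_\Omega$ are conditionally independent and Haar distributed
in clusters with residue fields of size $Q^f$.

We induct on $d$. The case $d=1$ is in Lemma \ref{index}. For $d \geq 2$, all the
$d_\Omega$ are less than $d$, unless only one label occurs and it has $e=f=1$. By
(\ref{volume}) this exception has probability
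\[ \sum_{h \geq 1}(Q-1)Q^{-hd(d+1)/2}=\frac{Q-1}{Q^{d(d+1)/2}-1}<1. \]
When it occurs, $g$ is Haar distributed in a smaller cluster with the same $Q$
and $d$, and we repeat. The repetition stops almost surely, and the law of each
step depends only on $Q$ and $d$. This completes the induction. It also shows
that $\Delta_X(g)$ is almost surely a non-negative integer.

The second step is to identify this law. Let $\mathcal{B}_d(Q,u)$ be the
expectation of $u^{\Delta_X(g)}t_X(g)$, with $\mathcal{B}_0=1$. Put
$\mathcal{B}=\sum_d\mathcal{B}_d$ and
$\mathcal{C}=\prod_\psi\Psi_{\deg\psi}\mathcal{B}$. The label $\Omega$
contributes $R_e\Psi_f\mathcal{B}_{d_\Omega}$ to the conditional expectation. For
fixed $\lambda$ and $l_\lambda$, the sum of the products of these contributions
is $R_e(\mathcal{C}_{l_\lambda})$.

By (\ref{volume}) and (\ref{delta}), with $Q$ in the role of $q$, the remaining
weight is
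\[ \prod_\lambda\omega(\lambda,l_\lambda)
\prod_{\lambda<\lambda'}(u^2/Q)^{k_\lambda n_{\lambda'}}. \]
The second product is exactly what the operators $Y^{k_\lambda}$ produce. Hence
\begin{equation} \label{product}
Z\mathcal{B}=\Big(\prod_{\lambda>0}[\mathcal{C}]_\lambda\Big)1,
\end{equation}
and the sums converge absolutely in each degree. By Lemma \ref{operators}, the
factors with $\lambda>1$ applied to $1$ give $\nabla Z\mathcal{B}$. So
$Z\mathcal{B}$ solves (\ref{eq}) for the constant family $\mathcal{C}$. In view
of (\ref{euler}) and $\mathcal{B}_1=t_{1,1}$, uniqueness gives $\mathcal{B}=B$.

Taking $\phi=x$ and $\gamma=0$ proves $\beta_n=B_n$. For $\alpha_n$, apply Lemmas
\ref{newton}, \ref{branch} and \ref{index} with $\phi=x$ and $\gamma=-1$ to the
polynomials in $O[x]$, without lowering the slopes. The computation is the same,
except that $\lambda=0$ is now allowed. So
$\sum_n\alpha_n=[\mathcal{C}]_0ZB=A$.

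For $\rho_n$ we argue as in \cite{BCFG}. We may assume that $F$ is nonzero modulo
$\pi$. Its reduction then has degree $i$ with probability
$q^i/(1+q+\cdots+q^n)$. Given $i$, Hensel's lemma writes $F$ uniquely as $gF'$,
with $g$ monic of degree $i$ and $F'$ congruent to a unit constant. The Jacobian
of this factorization is a unit. So $g$ and $g'$ are independent and Haar
distributed, with $g' \equiv x^{n-i}$. Thus
\[ (1+q+\cdots+q^n)\rho_n=\sum_iq^iA_iB_{n-i}=\Exp((q+1)b)_n. \]
The reciprocity laws are Theorem \ref{reciprocity}.
\end{proof}

We add three remarks. First, if $p \nmid n$ the formulas for $\alpha_n$ and
$\beta_n$ hold for $sl(n)$ as well. As in \cite{F}, one translates $x$, which
changes neither $t(g)$ nor $\Delta(g)$.

Second, $\Delta$ cannot be replaced by the valuation of the discriminant. For
monic quadratics that valuation can equal $1$ when $p$ is odd, but not over
$\mathbb{Z}_2$.

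Third, $A_n$ has no poles for $u^2 \leq q$, so the formula for $\alpha_n$
persists there. Let $M$ be an \'etale algebra with discriminant $d_M$. The
characteristic polynomial map on $O_M$ is generically $|{\rm Aut}\,M|$ to one,
and its Jacobian has absolute value $|d_M|q^{-\ind}$. So at $u^2=q$ the
coefficient of a splitting type in $A_n$ is $u^{\sum f_i(e_i-1)}$ times the mass
$\sum_M|d_M|/|{\rm Aut}\,M|$ of that type, which is the quantity computed in
\cite{S} and \cite{Bh}.

\section{Refining the Splitting Type in Types $B$, $C$ and $D$} \label{classical}

Assume now that $p$ is odd. A semisimple orbit of $sp(2n)$, or of the split
algebra $so(2n+1)$ or $so(2n)$, has eigenvalues $\pm z_1,\ldots,\pm z_n$, with an
extra $0$ for $so(2n+1)$. Put $g(x)=\prod_i(x-z_i^2)$. For $sp(2n)$ and
$so(2n+1)$ the basic invariants are the coefficients of $g$. For $so(2n)$ the
constant term is replaced by the Pfaffian $z_1 \cdots z_n$. A random orbit is
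obtained by choosing the basic invariants from Haar measure on $O$.

Give an irreducible factor of $g$, with root $\theta$, the {\it mark} $+$ if
$\theta$ is a square in $K(\theta)$. Give it the mark $r$ if $\theta$ has odd
valuation in $K(\theta)$, and the mark $-$ otherwise. The three marks say that
adjoining $\sqrt{\theta}$ is split, ramified or inert. In the unramified case,
$+$ and $-$ correspond to the positive and negative cycles of $\Phi$. The marked
type of $g$ is a monomial in variables $t^+_{e,f}$, $t^-_{e,f}$, $t^r_{e,f}$.
Define $\alpha_n$ and $\beta_n$ as before, using marked types and the weight
$u^{\Delta(g)}$.

\begin{theorem} \label{bcd} For $sp(2n)$, $so(2n+1)$ and $so(2n)$, over any local
field of odd residue characteristic, $\alpha_n$ and $\beta_n$ are rational
functions of $q$ and $u$ which do not otherwise depend on the field. They satisfy
$\alpha_n(q,u)=\beta_n(1/q,1/u)$. \end{theorem}

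\begin{proof}
Let $\Psi_k$ and $R_k$ preserve marks. Lemmas \ref{operators} and \ref{dual} hold
unchanged with the marked variables. By (the $*$-equivariance of) $\Exp$,
\begin{equation} \label{selfdual}
\xi^*=q\xi \quad \mbox{implies} \quad \Exp((q-1)\xi)^*=1/\Exp((q-1)\xi).
\end{equation}

Give an integral cluster $X$ with $0 \notin X$ the mark of $\phi$. All points of
$D$ are equivalent to $\theta$ under $\sim$. Since $p$ is odd, square classes in a
local field depend only on classes under $\sim$. So by (\ref{constant}), the mark
of a point $x \in D$ is read from the image of $\theta$ under the inclusion of
$L^\times/\!\sim$ in $K(x)^\times/\!\sim$. In particular the elements of
$\M_1(X)$ have the mark of $X$. We treat the clusters according to their marks,
and then return to $g$.

In a cluster marked $+$, every factor is marked $+$. In a cluster marked $-$, a
factor is marked $+$ or $-$ according as its relative residue degree is even or
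odd. So the series for these clusters are obtained from $B$ by the corresponding
substitutions. Call them $B^+$ and $B^-$, and let $b^+$ and $b^-$ be obtained from
$b$ in the same way. Then
\[ (b^\pm)^*=qb^\pm, \qquad
\log B^{\pm}=\sum_{j \geq 1}\frac1j\Psi_j\,b^{(\pm)^j}. \]

Let $\chi_m$ be the quadratic character of $\mathbb{F}_{q^m}^\times$, and put
$\chi(\psi)=\chi_f(\zeta)$ for a root $\zeta$ of $\psi$. Since
$\chi_{fj}(\zeta)=\chi_f(\zeta)^j$,
\begin{equation} \label{half}
\log\prod_\psi\Psi_fB^{\chi(\psi)}
=\sum_{m \geq 1}\frac1m\sum_{\zeta \in \mathbb{F}_{q^m}^\times}
\Psi_m\,b^{\chi_m(\zeta)}
=\log\Exp\Big((q-1)\frac{b^++b^-}{2}\Big).
\end{equation}
Call this product $S$. By (\ref{selfdual}), $S^*=1/S$.

In a cluster marked $r$, choose $\varpi$ in the square class of $\theta$. If $e$
is odd, then $X_\Omega$ is again marked $r$. If $e$ is even, then $h$ is odd. As
$\phi(x)^e/\varpi^h$ reduces to a root of $\psi$ for $x \in X_\Omega \cap D$, the
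mark of $X_\Omega$ is then $\chi(\psi)$.

The proof of Theorem \ref{main} now applies to clusters marked $r$. Their series
$B^r=\Exp(b^r)$ depends only on the size of the residue field, and has
$b^r_1=t^r_{1,1}$. Moreover $ZB^r$ solves (\ref{eq}), with $s=1$, for the family
of period $1$ given by
\[ C^\lambda=\Exp((q-1)b^r) \quad (e \mbox{ odd}), \qquad
C^\lambda=S \quad (e \mbox{ even}). \]
As in the definition of $b$, this determines $b^r$ and shows that its
coefficients are rational. Since $S^*=1/S$, Lemma \ref{dual} shows that
$q^{-1}(b^r)^*$ satisfies the same conditions, exactly as in Theorem
\ref{reciprocity}. Hence $(b^r)^*=qb^r$.

Now factor $g$ itself by labels, taking $\phi=x$ and $\varpi=\pi$. The cluster
with label $(h/e,\psi)$ is marked $r$ if $h$ is odd. If $h$ is even then $e$ is
odd, and the mark is $\chi(\psi)$. For $sp(2n)$ and $so(2n+1)$, the computation
leading to (\ref{product}) therefore gives
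\begin{equation} \label{top}
Z\sum_n\beta_n=V, \qquad \sum_n\alpha_n=[C^0]_0V,
\end{equation}
where $V$ solves (\ref{eq}), with $s=1$, for the family of period $2$ given by
\[ C^\lambda=\Exp((q-1)b^r) \quad (h \mbox{ odd}), \qquad
C^\lambda=S \quad (h \mbox{ even}). \]
This proves rationality. The family is its own dual by (\ref{selfdual}). So Lemma
\ref{dual} gives $V=Z\iota[C^0]_0V$, which is the reciprocity law.

For $so(2n)$ with $n \geq 1$, put $\delta=(-1)^ng(0)$, the square of the Pfaffian.
The law of $g$ has density
\[ \frac12\sum_\vartheta\vartheta(\delta)\,|\delta|^{-1/2} \]
with respect to Haar measure, where $\vartheta$ runs over the four characters of
$K^\times/K^{\times2}$. The event $g \equiv x^n$ still has probability $q^{-n}$.
We treat each $\vartheta$ separately, taking $s=\vartheta(\pi)q^{1/2}$.

The roots with label $\Omega$ have product equivalent under $\sim$ to
$(\pi^{hf}\nu)^{d_\Omega}$, where $\nu$ is a unit lifting the norm of
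$(-1)^{e+1}\zeta$ to $\mathbb{F}_q$. The powers of $\pi$ account for the factor
$s^k$ in $\omega(\lambda,l)$. If $\vartheta$ is trivial on units, nothing else
changes. Otherwise the label $\Omega$ acquires the sign
$\chi_f((-1)^{e+1}\zeta)^{d_\Omega}$. For even $h$ this is
$\chi(\psi)^{d_\Omega}$.

Let $\varepsilon$ be the identity in the first case. In the second case let it
multiply the part of degree $d$ by $(-1)^d$. Counting elements of
$\mathbb{F}_{q^m}^\times$ as in (\ref{half}), the family becomes
\[ C^\lambda=\Exp\Big((q-1)\frac{b^r+\varepsilon b^r}{2}\Big) \quad
(h \mbox{ odd}), \qquad
C^\lambda=\Exp\Big((q-1)\frac{b^++\varepsilon b^-}{2}\Big) \quad
(h \mbox{ even}). \]
All sums converge absolutely, since $|\delta|^{-1/2}$ is integrable. So
(\ref{top}) holds for the integrals weighted by
$\vartheta(\delta)|\delta|^{-1/2}$. As $\varepsilon$ commutes with $*$, the family
is again its own dual, and Lemma \ref{dual} gives reciprocity for each
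$\vartheta$. The sum over $\vartheta$ is invariant under
$q^{1/2} \mapsto -q^{1/2}$, so its coefficients lie in $\mathbb{Q}(q,u)$.
\end{proof}

The restriction on $p$ in Theorem \ref{bcd} cannot be dropped. For $sp(2)=sl(2)$
and $u=1$, the probability of the mark $+$ is $q/(2q+2)$ when $q$ is odd. At $q=2$
this formula gives $1/3$, whereas the squares in $\mathbb{Z}_2$ have measure
$1/6$.

Theorems \ref{main} and \ref{bcd} cover the classical Lie algebras at all very
good primes, which is the hypothesis on the characteristic made in \cite{F}. We do
not know whether the exceptional Lie algebras obey the same uniformity and
reciprocity.

\end{document}
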